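\documentclass[10pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Proj}{\mathrm{Proj}}
\newcommand{\ch}{\mathrm{ch}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
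\newtheorem{rem}[thm]{Remark}
\newtheorem{qu}[thm]{Question}
\newenvironment{dem}{\noindent{\bf Proof.}}{\hfill$\square$\medskip}


\begin{document}

\title{Fano manifolds that do not deform to their complex conjugates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\geq 11$. We construct a rigid Fano manifold of dimension $n$, over
$\Q(\sqrt{-3})$, which is not deformation equivalent to its complex conjugate.
Thus, a deformation family of Fano manifolds need not contain any variety defined
over $\Q$, or even over $\R$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

Let $X$ be a smooth complex projective variety, and let $\sigma$ be an automorphism
of the field $\C$. Applying $\sigma$ to the equations of $X$ gives its conjugate
$X^\sigma$. Serre \cite{S} discovered that $X$ and $X^\sigma$ need not be
homeomorphic. The complex conjugate $\overline X$ is diffeomorphic to $X$, but it
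may still lie in another deformation class: see Kharlamov--Kulikov \cite{KK} and
Catanese \cite{C}. The group $\Gal(\overline\Q/\Q)$ even acts faithfully on the
irreducible components of moduli spaces of surfaces (Easton--Vakil \cite{EV}), and on
their connected components (Bauer--Catanese--Grunewald \cite{BCG},
Gonz\'alez-Diez and Jaikin-Zapirain \cite{GJ}).

Fano manifolds of a given dimension form finitely many deformation families
\cite{KMM}, which are permuted by $\Gal(\overline \Q/\Q)$. This raises the following
problem.

\begin{qu}\label{MainQu}
Is every Fano manifold deformation equivalent to its conjugates? Does every
deformation family of Fano manifolds contain a variety defined over $\Q$? Is every
rigid Fano manifold defined over $\Q$?
\end{qu}

Up to dimension three the answers are positive, as one reads from the classification
(see \cite{MM}, and the models given in \cite{CCGK}). In higher dimension, the usual
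sources of Fano manifolds are toric and homogeneous varieties, zero loci of sections
of homogeneous bundles, and moduli spaces of bundles on curves. They give families
with a geometrically irreducible parameter space over $\Q$, which are therefore
Galois-stable. The examples of the first paragraph rely on fundamental groups, or on
blow-ups of special configurations of points. Fano manifolds, by contrast, are simply
connected and have unobstructed deformations.

We show that all three parts of Question \ref{MainQu} have a negative answer, in every
dimension $n\geq 11$. To our knowledge, these are the first deformation families of
Fano manifolds that are moved by the Galois group.

The result is stated in Section \ref{SecThm} and proved in Section \ref{SecProof}.
Sections \ref{SecDef} to \ref{SecChir} prepare the proof, which has two ingredients.
\begin{enumerate}
\item A primitive cube root of unity $q$ determines a Fano fourfold $F_q$, acted upon
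by a two-dimensional torus $T$. It parametrises left ideals in a sheaf of algebras on
$\P^2$, locally given by the relation $vu=quv$. Such models of Severi--Brauer
varieties are due to Artin \cite{A}. Smooth models in degree three were
constructed by Maeda \cite{M}; see also Kresch--Tschinkel \cite{KT}. We give a direct
proof of smoothness, since we need explicit charts. The new point is that the pair
$(F_q,T)$ is Fano, has no equivariant deformations, and determines $q$.
\item The variety $F_q$ alone is isomorphic to its conjugate, and it is not rigid.
We remove both defects by twisting $F_q$ by a $T$-torsor over a product of two
projective spaces. Twists of this kind are a standard way of producing Fano
manifolds; see for instance \cite{PS}. Here the torsor is chosen so that the
deformations of $F_q$ get twisted into line bundles without sections, and so that
every isomorphism between the twists is $T$-equivariant.
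\end{enumerate}
We do not decide whether the Galois action on families of Fano manifolds is faithful:
see Question \ref{QuFaithful}.

\section{Statement of the result.}\label{SecThm}

\begin{thm}\label{MainTh}
Let $n\geq 11$. There is a Fano manifold $X$ of dimension $n$, defined over
$\Q(\sqrt{-3})$, with the following properties.
\begin{enumerate}
\item It is rigid: $H^1(X,T_X)=0$.
\item It is not deformation equivalent to its complex conjugate $\overline X$.
In particular, $X$ and $\overline X$ are not isomorphic.
\item Let $k$ be a subfield of $\C$. The deformation family of $X$ contains a
variety defined over $k$, if and only if $\sqrt{-3}\in k$.
\end{enumerate}
\end{thm}

\section{Notation, and recollections.}

Varieties are over $\C$, unless another field is mentioned. Put
$\zeta:=\exp(2\pi \sqrt{-1}/3)$. The tangent bundle and the canonical bundle of a
smooth variety $V$ are denoted by $T_V$ and $\omega_V$.

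\subsection{Fano manifolds.}
A Fano manifold is a smooth connected projective variety $V$, with $\omega_V^{-1}$
ample. It is \emph{rigid} if $H^1(V,T_V)=0$. The group $\Aut(V)$ is linear algebraic,
with Lie algebra $H^0(V,T_V)$. The vanishing theorems of Kodaira and Akizuki--Nakano
(\cite{L}, Section 4.2) give
\begin{equation}\label{Vanish}
H^i(V,\omega_V^{-r})=0\quad (i\geq 1,\ r\geq 0),\qquad\quad H^i(V,T_V)=0\quad (i\geq 2).
\end{equation}
Consider smooth proper morphisms over connected complex spaces, all of whose fibres
are Fano manifolds. Being fibres of the same such morphism generates an equivalence
relation, called \emph{deformation equivalence}. Its classes are the
\emph{deformation families}.

\subsection{Torus actions.}\label{SecTorus}
Let $\epsilon_0,\epsilon_1,\epsilon_2$ be the standard basis of $\Z^3$. Put
\[ M:=\{w=(w_0,w_1,w_2)\in\Z^3,\ w_0+w_1+w_2=0\}, \]
and let $T$ be the split torus over $\Q$ with character group $M$. The character of a
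finite-dimensional $T$-module $N$ is written
$\ch(N)=\sum_w \dim(N_w)\,t^w$.

Let $V$ be a smooth projective $T$-variety, with finitely many fixed points. If $\cE$
is a $T$-linearised vector bundle, its cohomology groups are $T$-modules, and so are
its fibres $\cE_x$ at fixed points. The \emph{weights at $x$} are those of the
cotangent space of $V$ at $x$. We use three classical facts.
\begin{itemize}
\item[(T1)] (Borel.) Every non-empty $T$-stable closed subset of $V$ contains a fixed
point.
\item[(T2)] (Atiyah--Bott \cite{AB}.) One has
\[ \sum_i(-1)^i\,\ch\, H^i(V,\cE)=\sum_{x\in V^T}\frac{\ch(\cE_x)}{\prod_w(1-t^w)}, \]
where $w$ runs through the weights at $x$, with multiplicities.
\item[(T3)] If two $T$-linearised line bundles have isomorphic fibres at every fixed
point, they are numerically equivalent. Indeed, $H^*_T(V,\Q)$ injects into
$H^*_T(V^T,\Q)$; see \cite{GKM}.
\end{itemize}

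\section{Deformation families, via Hilbert schemes.}\label{SecDef}

The next statement is standard. We recall the argument.

\begin{lem}\label{LemDef}
Let $V$ and $V'$ be deformation equivalent Fano manifolds.
\begin{enumerate}
\item For every $\sigma\in\Aut(\C)$, the conjugates $V^\sigma$ and $V'^\sigma$ are
deformation equivalent.
\item If $V$ and $V'$ are both rigid, they are isomorphic.
\end{enumerate}
\end{lem}

\begin{dem}
By \cite{KMM}, there is an integer $r\geq 1$ such that $\omega^{-r}$ is very ample on
every Fano manifold of dimension $\dim(V)$. Put $N:=h^0(V,\omega_V^{-r})-1$. By
(\ref{Vanish}), this number is constant in the deformation family of $V$. The Fano
manifolds of dimension $\dim(V)$, embedded in $\P^N$ by the complete linear system of
$\omega^{-r}$, form an open subscheme $\cH$ of the Hilbert scheme of $\P^N$. It is
defined over $\Q$.

Locally on its base, a family of such Fano manifolds is pulled back from $\cH$.
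Since $\PGL_{N+1}$ is connected, two members of $\cH(\C)$ are thus deformation
equivalent exactly when they lie in the same connected component of $\cH_\C$.
These components are permuted by $\Aut(\C)$, whence (1).

Let $Z\in\cH(\C)$ have normal bundle $\mathcal N$. By (\ref{Vanish}) and the Euler
sequence, $H^1(Z,T_{\P^N}|_Z)=0$, and
$H^0(\P^N,T_{\P^N})\to H^0(Z,T_{\P^N}|_Z)$ is onto. Since $H^2(Z,T_Z)=0$, we get
$H^1(Z,\mathcal N)=0$. So $\cH$ is smooth, and the connected components of $\cH_\C$
are irreducible. If $Z$ is rigid, then $H^0(\P^N,T_{\P^N})\to H^0(Z,\mathcal N)$ is
onto, so that the $\PGL_{N+1}$-orbit of $Z$ is Zariski open. An irreducible variety
contains at most one open orbit. This proves (2).
\end{dem}

\section{A Fano fourfold, built from the quantum plane.}\label{SecFour}

Fix $q\in\{\zeta,\zeta^2\}$.

\subsection{A sheaf of algebras on $\P^2$.}
Let $S$ be the associative algebra generated by $x_0,x_1,x_2$, where $x_2$ is central
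and $x_1x_0=qx_0x_1$. It is $\Z^3$-graded, with $x_i$ in degree $\epsilon_i$. Denote by
$S_d$ its part of total degree $d$. The elements $s_i:=x_i^3$ are central. Put
\[ \P^2:=\Proj\,\C[s_0,s_1,s_2],\qquad U_k:=\{s_k\neq 0\},\qquad U:=U_0\cap U_1\cap U_2. \]
Let $\cA$ be the sheaf of algebras on $\P^2$ associated with $\bigoplus_d S_{3d}$. Thus,
$\cA(U_k)$ is the part of total degree zero of $S[s_k^{-1}]$.

Given $k$, let $(i,j,k)$ be the cyclic permutation of $(0,1,2)$ ending with $k$. The
following notation, which depends on $k$, is used throughout:
\[ u:=x_ix_k^{-1},\quad v:=x_jx_k^{-1},\qquad
a:=\epsilon_i-\epsilon_k,\quad b:=\epsilon_j-\epsilon_k,\qquad h_k:=-a-b. \]
The pair $(a,b)$ is a basis of $M$. For each of the three values of $k$, one has
\[ vu=quv,\qquad f:=u^3=s_i/s_k,\qquad g:=v^3=s_j/s_k. \]
The functions $f,g$ are coordinates on $U_k$; denote by $z_k$ the origin. The algebra
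$\cA(U_k)$ is $\C\langle u,v\rangle/(vu-quv)$. It is free over $\C[f,g]$, with basis the
nine monomials $u^\mu v^\nu$, $0\leq\mu,\nu\leq 2$. For $z\in U$, the fibre $\cA_z$ is
a symbol algebra of degree three, hence isomorphic to the algebra of $3\times 3$
matrices.

The grading defines an action of $T$ on $(\P^2,\cA)$, for which $u,v,f,g$ have weights
$a,b,3a,3b$. The open orbit in $\P^2$ is $U$, and the fixed points are $z_0,z_1,z_2$.
The $3$-torsion subgroup $G\subset T$ acts trivially on $\P^2$.

\subsection{The fourfold and its charts.}
In the Grassmann bundle of rank three quotients of $\cA$, let $\cI$ be the closed
subscheme where the kernel is a left ideal. Over $U$, this is the Severi--Brauer
scheme of $\cA$. It is smooth over $U$. If $\cA_z=\End(N)$, its fibre at $z$ is the
plane $\P(N)$ of lines in $N$, a line corresponding to its annihilator.

\begin{defi}
Let $F=F_q$ be the closure of $\cI|_U$ in $\cI$, with its reduced structure. Denote
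by $\pi:F\to\P^2$ the projection, by $\cM$ the universal quotient of $\pi^*\cA$, and by
$e\in H^0(F,\cM)$ the image of $1$.
\end{defi}

Thus, $F$ is an integral projective $T$-variety of dimension four. The bundle $\cM$ is
$T$-linearised, and $e$ is invariant. The whole construction makes sense over
$\Q(\zeta)$, and $\sigma\in\Aut(\C)$ carries the $T$-variety $F_q$ to $F_{\sigma(q)}$.

\begin{prop}\label{PropCharts}
Let $W_{k,1},W_{k,2},W_{k,3}$ be the open subsets of $\pi^{-1}(U_k)$, on which the
triples below are bases of $\cM$. They cover $\pi^{-1}(U_k)$. Each of them is
isomorphic to $\A^4$, with coordinates of the indicated weights.
\[
\begin{array}{c|c|c|c|c}
\text{chart} & \text{basis of }\cM & \text{weights of coordinates} & \text{their sum} &
\text{weight of the basis of }\det\cM\\ \hline
W_{k,1} & e,\ ue,\ u^2e & 3a,\ b,\ b-a,\ b-2a & 3b & 3a\\
W_{k,2} & e,\ ve,\ v^2e & 3b,\ a,\ a-b,\ a-2b & 3a & 3b\\
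W_{k,3} & e,\ ue,\ ve & a,\ b,\ 2a-b,\ 2b-a & 2a+2b & a+b
\end{array}
\]
In particular $F$ is smooth, and $T$ acts faithfully on $F$. There are nine fixed
points, namely the origins of the charts. Three of them lie over each $z_k$.
\end{prop}

\begin{dem}
Let $N$ be a three-dimensional $\cA(U_k)$-module, generated by $e$. Assume that the span
$N_1$ of $e,ue,ve$ is not $N$. Then $N_1$ is not stable under both $u$ and $v$, so that it
has dimension two. Say $e,ue$ is a basis of $N_1$; the other case is symmetric.
If $u^2e$ belonged to $N_1$, then $N_1$ would be stable under $u$. It would then
contain $vue=quve$ and $v^2e\in \C ve+\C vue$, hence be stable under $v$ as well. So
$e,ue,u^2e$ is a basis of $N$. This shows that the three charts cover.

Consider the open subscheme of $\cI|_{U_k}$ where $e,ue,u^2e$ is a basis. There, the
matrix of $u$ is determined by $u^3e=fe$. Write
\[ ve=c(u)e,\qquad c(u)=c_0+c_1u+c_2u^2. \]
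The relation $vu=quv$ forces $v=c(u)D$, where $D$ is the operator $u^\mu e\mapsto q^\mu u^\mu e$.
Conversely, let $f,c_0,c_1,c_2$ be elements of any commutative $\C$-algebra, and define $u$ and $v$
by these formulas. Since $q^3=1$, one has $Du=quD$. Hence $vu=quv$, and
$v^3=c(u)c(qu)c(q^2u)$ is the scalar
\begin{equation}\label{Norm}
g=c_0^3+c_1^3f+c_2^3f^2-3c_0c_1c_2f .
\end{equation}
So our open subscheme is $\A^4$, with coordinates $f,c_0,c_1,c_2$. Being integral and
meeting $\cI|_U$, it equals $W_{k,1}$. The weight of $c_\mu$ is $b-\mu a$. Exchanging
$u$ with $v$, and $q$ with $q^2$, settles the case of $W_{k,2}$.

We turn to $W_{k,3}$. Over $U$, the operator $u$ on $\cM$ is conjugate to $qu$, so that
its trace vanishes. The same holds for $v$. Since $F$ is integral, both traces vanish
on $W_{k,3}$. Putting $e_1:=ue$ and $e_2:=ve$, we can therefore write
\begin{align*}
ue_1&=r_1e-\gamma e_1+\alpha e_2, & ve_1&=q\,ue_2,\\
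ue_2&=r_2e+\beta e_1+\gamma e_2, & ve_2&=r_3e+\delta e_1-q\beta e_2.
\end{align*}
Compare the coefficients of $e_1$ and $e_2$ in $vue_1=quve_1$, and those of $e_1$ in
$vue_2=quve_2$. Using $1+q+q^2=0$, one finds
\[ r_2=q\alpha\delta-q^2\beta\gamma,\qquad r_1=-\alpha\beta-\gamma^2,\qquad
r_3=-q^2\beta^2-q\gamma\delta. \]
The chart $W_{k,3}$ is closed in a standard affine chart of the Grassmann bundle. Its
ring of functions is generated by the entries of the matrices of $u$ and $v$, because
these determine $f$, $g$, and all vectors $u^\mu v^\nu e$. Hence
$(\alpha,\beta,\gamma,\delta):W_{k,3}\to\A^4$ is a closed immersion.

The chart is not empty. Indeed, over a point of $U$, take $e=n+vn$, where $n$ is an
eigenvector of $u$ in the simple module. As $n,vn,v^2n$ are eigenvectors of $u$ for
distinct eigenvalues, $e,ue,ve$ are independent. Thus $W_{k,3}$ has dimension four, and
the closed immersion is an isomorphism. The weights of $\alpha,\beta,\gamma,\delta$ are
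$2a-b,\,b,\,a,\,2b-a$.

The last assertions follow from the table. Note that the nine sums of weights are
pairwise distinct: they are the six vectors $3(\epsilon_i-\epsilon_j)$, $i\neq j$, and the
three vectors $-2h_k$.
\end{dem}

\begin{prop}\label{PropFano}
The variety $F$ is a Fano manifold.
\end{prop}

\begin{dem}
By the table, at every fixed point over $z_k$, the fibre of $\omega_F\otimes\det\cM$ has
weight $3a+3b$. So does the fibre of $\pi^*\omega_{\P^2}$, which is spanned by
$df\wedge dg$. By (T3), $\omega_F^{-1}$ is numerically equivalent to
$\det\cM\otimes\pi^*\cO(3)$.

Elements of $S_3$ are sections of $\cA\otimes\cO(1)$. So any $y,y'\in S_3$ define a
section $e\wedge ye\wedge y'e$ of $L:=\det\cM\otimes\pi^*\cO(2)$. The four elements
$s_ku$, $s_ku^2$, $s_kv$, $s_kv^2$ lie in $S_3$. Hence, on each of the nine charts, one
of these sections generates $L$. Thus $L$ is globally generated. It is also ample on
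the fibres of $\pi$, by the Pl\"ucker embedding. It follows that
$L\otimes\pi^*\cO(1)$ is ample, and so is $\omega_F^{-1}$.
\end{dem}

\section{Vector fields and deformations of the fourfold.}\label{SecCoh}

\begin{prop}\label{PropH0}
One has $H^0(F,T_F)=\Lie(T)$.
\end{prop}

\begin{dem}
The general fibre of $\pi$ is connected, so that $\pi_*\cO_F=\cO_{\P^2}$. By
Blanchard's lemma (\cite{BSU}, Proposition 4.2.1), the group $\Aut^0(F)$ then acts on
$\P^2$, compatibly with $\pi$. This action preserves the set of critical values of
$\pi$. That set is the triangle $\P^2-U$. Indeed, $\pi$ is smooth over $U$, whereas by
(\ref{Norm}) it is critical along $\{c_0=c_1=c_2=0\}\subset W_{k,1}$, which maps onto
the line $\{g=0\}\subset U_k$. So the image of $\Aut^0(F)$ in $\PGL_3$ is the diagonal
torus, which is also the image of $T$. Denoting by $K$ the kernel of
$\Aut^0(F)\to\PGL_3$, we get
\[ H^0(F,T_F)=\Lie(T)\oplus\Lie(K). \]

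Assume that the $T$-module $\Lie(K)$ contains a weight vector $\xi\neq 0$, of weight $w$.
Pick $z\in U$, and put $\Pi:=\pi^{-1}(z)$. The $T$-translates of $\Pi$ are dense in $F$,
so that $\xi|_\Pi\neq 0$. As a $G$-module, $H^0(\Pi,T_\Pi)=\cA_z/\C$. It has a basis
formed by the eight monomials $u^\mu v^\nu\neq 1$, on which $G$ acts by distinct
non-trivial characters. Since $\xi|_\Pi$ is an eigenvector of $G$, it is a non-zero
multiple of one of these monomials, and $w\neq 0$.

The cube of that monomial is a non-zero scalar. Hence $\xi|_\Pi$ is a semisimple
element of $\Lie(\Aut(\Pi))$. On the other hand, $\xi$ is nilpotent, being a vector of
non-zero weight in the Lie algebra of the linear algebraic group $\Aut(F)$. Its image
$\xi|_\Pi$, under the homomorphism of algebraic groups $K\to\Aut(\Pi)$, is then
nilpotent too. This contradicts $\xi|_\Pi\neq 0$. So $\Lie(K)=0$.
\end{dem}

The computation of $H^1(F,T_F)$ rests on an identity between rational functions. Put
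\[ \Phi(y_1,y_2,y_3,y_4):=\frac{y_1^{-1}+y_2^{-1}+y_3^{-1}+y_4^{-1}}
{(1-y_1)(1-y_2)(1-y_3)(1-y_4)}. \]

\begin{lem}\label{LemIdentity}
In the field $\Q(A,B)$, one has
\begin{multline*}
\Phi\Big(A^3,B,\frac BA,\frac B{A^2}\Big)+\Phi\Big(B^3,A,\frac AB,\frac A{B^2}\Big)
+\Phi\Big(A,B,\frac{A^2}B,\frac{B^2}A\Big)\\
=\frac1{(1-A)(1-B)}+\frac1{(1-A^3)(1-B^3)}-\frac1{AB}.
\end{multline*}
\end{lem}

\begin{dem}
Put $P:=1+A+A^2$, $Q:=1+B+B^2$ and $R:=(A^2-B)(B^2-A)$. After multiplication by
$AB(1-A^3)(1-B^3)$, the formula to be proved reads
\[ \frac{AQ(B+A^3P)}{(A-B)(A^2-B)}+\frac{BP(A+B^3Q)}{(B-A)(B^2-A)}
+\frac{PQ(A+B)(A^2+B^2)}{R}=PQ(A+B-1)+AB. \]
Multiplying by $(A-B)R$ and expanding, one checks that
\[ \frac{A^4}{(A-B)(A^2-B)}+\frac{B^4}{(B-A)(B^2-A)}+\frac{(A+B)(A^2+B^2)}{R}
=A+B-1+\frac{AB}{R}, \]
\[ \frac{Q}{(A-B)(A^2-B)}+\frac{P}{(B-A)(B^2-A)}=1-\frac{PQ}{R}. \]
Now add $PQ$ times the first of these equalities, to $AB$ times the second.
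\end{dem}

\begin{prop}\label{PropH1}
The $T$-module $H^1(F,T_F)$ has dimension three. Its weights are
\[ h_0=(2,-1,-1),\qquad h_1=(-1,2,-1),\qquad h_2=(-1,-1,2). \]
\end{prop}

\begin{dem}
Apply (T2) to $\cE=T_F$. By Proposition \ref{PropCharts}, the three fixed points over
$z_k$ contribute the left side of Lemma \ref{LemIdentity}, evaluated at $A=t^a$ and
$B=t^b$. Moreover,
\[ \sum_{k=0}^2\frac1{(1-t^a)(1-t^b)}=\sum_{k=0}^2\frac1{(1-t^{3a})(1-t^{3b})}=1, \]
by (T2) for the structure sheaf of a projective plane. Taking (\ref{Vanish}) and
Proposition \ref{PropFano} into account, we obtain
\[ \ch\,H^0(F,T_F)-\ch\,H^1(F,T_F)=2-t^{h_0}-t^{h_1}-t^{h_2}. \]
Proposition \ref{PropH0} states that $\ch\,H^0(F,T_F)=2$. The result follows.
\end{dem}

\section{Recovering the root of unity from the torus action.}\label{SecChir}

Exchanging $x_0$ and $x_1$ gives an isomorphism of varieties
$F_\zeta\simeq F_{\zeta^2}$. It does not commute with $T$, and this cannot be repaired.

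\begin{prop}\label{PropChiral}
There is no $T$-equivariant isomorphism between $F_\zeta$ and $F_{\zeta^2}$.
\end{prop}

\begin{dem}
Let $q,q'\in\{\zeta,\zeta^2\}$, and let $\phi:F_q\to F_{q'}$ be a $T$-equivariant
isomorphism. Denote by $\pi$ and $\pi'$ the two projections to $\P^2$. We must show
that $q=q'$.

Let us first see that $\phi$ maps some smooth fibre of $\pi$ to a smooth fibre of
$\pi'$. A fixed point is determined by the sum of its weights, and the table of
Proposition \ref{PropCharts} does not depend on $q$. So $\phi$ sends the fixed points
over $z_2$, to the fixed points over $z_2$. Consider the closed $T$-stable subset
\[ Z:=\pi'(\phi(\pi^{-1}(z_2)))\subset\P^2. \]
By (T1), every fixed point of $Z$ is the image of a fixed point of $\pi^{-1}(z_2)$, hence
equals $z_2$. The closure of an orbit of positive dimension in $\P^2$ contains at least two
fixed points. Therefore $Z=\{z_2\}$.

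Since $\pi$ is proper, $\pi'\circ\phi$ maps $\pi^{-1}(z)$ into the affine variety
$U_2$, for all $z$ in a neighbourhood of $z_2$. Choose such a $z$ in $U$. The plane
$\Pi:=\pi^{-1}(z)$ is then mapped to a point $z'$. As the $T$-translates of $\Pi$ are
dense, the orbit of $z'$ is dense; that is, $z'\in U$. Thus, $\phi$ restricts to a
$G$-equivariant isomorphism from $\Pi$ onto the plane $\Pi':=\pi'^{-1}(z')$.

Now, let $g_1,g_2$ be commuting automorphisms of a plane $\P(N)$. Lift them to
$\tilde g_1,\tilde g_2\in\GL(N)$. The scalar
$\tilde g_1\tilde g_2\tilde g_1^{-1}\tilde g_2^{-1}$ depends only on the isomorphism class
of the triple $(\P(N),g_1,g_2)$. We compute it for $\Pi=\P(N)$, where $\cA_z=\End(N)$,
using the notation attached to $k=2$. Take for $g_1,g_2$ the elements of $G$ on which
the characters $(a,b)$ have values $(\zeta,1)$ and $(1,\zeta)$. They act on $\cA_z$ by
\[ g_1:(u,v)\mapsto(\zeta u,v),\qquad g_2:(u,v)\mapsto(u,\zeta v). \]
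Let $m=\pm1$ be such that $q^m=\zeta$. Then $g_1$ is conjugation by $v^m$, and $g_2$ is
conjugation by $u^{-m}$. These two operators lift the actions of $g_1$ and $g_2$ on
$\Pi$. Their commutator is
\[ v^mu^{-m}v^{-m}u^m=q^{-m^2}=q^{-1}. \]
For $\Pi'$, and the same $g_1,g_2\in G$, one finds $q'^{-1}$. Hence $q=q'$.
\end{dem}

\section{Proof of Theorem \ref{MainTh}.}\label{SecProof}

Put $d:=n-7$, so that $d\geq 4$, and
\[ Y:=\P^3\times\P^d. \]
For $w\in M$, put $\cO(w):=\cO_Y(w_0,w_1)$. This is an isomorphism $M\to\Pic(Y)$. Let
$E\to Y$ be the $T$-torsor, defined over $\Q$, whose line bundle associated with the
character $w$ is $\cO(w)$. Define
\[ p:X_q:=E\times^TF_q\longrightarrow Y. \]
This is a Zariski locally trivial fibration with fibre $F_q$. So $X_q$ is a smooth
complete connected variety of dimension $n$, defined over $\Q(\zeta)$. For
$\sigma\in\Aut(\C)$, one has $X_q^\sigma=X_{\sigma(q)}$.

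Being commutative, $T$ acts on $X_q$ over $Y$, and every fibre of $p$ is
$T$-equivariantly isomorphic to $F_q$. A $T$-linearised vector bundle $\cE$ on $F_q$
induces a vector bundle on $X_q$. Its $i$-th direct image under $p$ is the bundle
associated with $H^i(F_q,\cE)$. It is the direct sum of the $\cO(w)$, where $w$ runs
through the weights of this $T$-module.

\begin{prop}\label{PropXFano}
The variety $X=X_q$ is a Fano manifold.
\end{prop}

\begin{dem}
By Proposition \ref{PropCharts}, the fibres of $\omega_F^{-1}$ at the nine fixed points
have weights $3(\epsilon_i-\epsilon_j)$ and $2h_k$. All coordinates of these vectors are
$\geq-3$. Choose $r\geq1$ such that $\omega_F^{-r}$ is globally generated. For each
fixed point, pick a section which is a weight vector and does not vanish there. Its
weight is $rw$, where $w$ is the corresponding vector in the list above. By (T1), these
nine sections have no common zero. They induce a surjection
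\[ \bigoplus_w p^*\cO(rw)\longrightarrow\omega_{X/Y}^{-r}. \]
Put $L:=\omega_{X/Y}^{-1}\otimes p^*\cO_Y(3,3)$. We have shown that $L^r$ is globally
generated. Moreover, $L$ is ample on the fibres of $p$, by Proposition \ref{PropFano}.
Since $\cO_Y(1,d-2)$ is ample, so is
\[ \omega_X^{-1}=\omega_{X/Y}^{-1}\otimes p^*\cO_Y(4,d+1)=L\otimes p^*\cO_Y(1,d-2). \]
\end{dem}

\begin{prop}\label{PropXRigid}
The Fano manifold $X=X_q$ is rigid, and $T$ is the radical of the linear algebraic
group $\Aut^0(X)$.
\end{prop}

\begin{dem}
Propositions \ref{PropH0} and \ref{PropH1} give
\[ p_*T_{X/Y}=\Lie(T)\otimes\cO_Y,\qquad
R^1p_*T_{X/Y}=\cO_Y(2,-1)\oplus\cO_Y(-1,2)\oplus\cO_Y(-1,-1). \]
The first bundle has no $H^1$, and the second has no $H^0$. By the Leray spectral
sequence, $H^1(X,T_{X/Y})=0$. Since $Rp_*\cO_X=\cO_Y$, one also has
$H^i(X,p^*T_Y)=H^i(Y,T_Y)$, which vanishes for $i=1$. The exact sequence
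\[ 0\to T_{X/Y}\to T_X\to p^*T_Y\to0 \]
then yields $H^1(X,T_X)=0$, together with an exact sequence of Lie algebras
\[ 0\to\Lie(T)\to H^0(X,T_X)\to\mathfrak{sl}_4\oplus\mathfrak{sl}_{d+1}\to0. \]
The quotient is semisimple, and $T$ acts faithfully on $X$. The second claim follows.
\end{dem}

\begin{prop}\label{PropXChiral}
The varieties $X_\zeta$ and $X_{\zeta^2}$ are not isomorphic.
\end{prop}

\begin{dem}
Assume that $\phi:X_\zeta\to X_{\zeta^2}$ is an isomorphism. It identifies the radicals of
the two connected automorphism groups. By Proposition \ref{PropXRigid}, there is an automorphism
$\theta$ of $T$ such that $\phi(t\cdot x)=\theta(t)\cdot\phi(x)$, for all $t$ and $x$.

Let us show that $\theta$ is the identity. The fixed locus of $T$ in $X_q$ is the disjoint
union of nine sections of $p$, one for each fixed point $x\in F_q$. The conormal bundle of
such a section is $\bigoplus\cO(w)$, where $w$ runs through the four distinct weights
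at $x$, and $T$ acts on the summand $\cO(w)$ through $w$. Let $\Sigma\subset X_\zeta$ be
one of these sections. Then $\Sigma':=\phi(\Sigma)$ is one of the sections in
$X_{\zeta^2}$. The isomorphism $\Sigma\to\Sigma'$ is an automorphism of
$Y=\P^3\times\P^d$. Because $d\neq3$, it acts trivially on $\Pic(Y)$. It pulls back the
conormal summand of weight $w$ along $\Sigma'$, to the summand of weight $w\circ\theta$
along $\Sigma$. Hence $\cO(w\circ\theta)\simeq\cO(w)$, that is, $w\circ\theta=w$. The four
weights along $\Sigma'$ span $M\otimes\Q$. So $\theta$ is the identity, and $\phi$ is
$T$-equivariant.

Next, we show that $\phi$ maps a fibre of $p$ onto a fibre of the projection
$p':X_{\zeta^2}\to Y$. Take $k=2$, and let $\lambda:\Gm\to T$ be the cocharacter on
which $a$ and $b$ both equal $-1$. All four coordinates of the chart $W_{2,3}$ have
weight $-1$ under $\lambda$. So every point of this chart tends to its origin $x$, under
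$\lambda(t)$, as $t\to0$. Identify $F_\zeta$ with a fibre of $p$. The morphism
$p'\circ\phi$ is $T$-invariant, hence takes the constant value $p'(\phi(x))$ on
$W_{2,3}$, and therefore on its closure $F_\zeta$. Thus $\phi$ maps $F_\zeta$ into a
fibre of $p'$. Both are smooth connected projective fourfolds, so that $\phi$ restricts to a
$T$-equivariant isomorphism $F_\zeta\simeq F_{\zeta^2}$. This contradicts Proposition
\ref{PropChiral}.
\end{dem}

We can now conclude. Take $X:=X_\zeta$, so that $\overline X=X_{\zeta^2}$. Both are
rigid Fano manifolds of dimension $n$, defined over $\Q(\zeta)=\Q(\sqrt{-3})$, by
Propositions \ref{PropXFano} and \ref{PropXRigid}. This gives item (1) of Theorem
\ref{MainTh}. They are not isomorphic, by Proposition \ref{PropXChiral}. Item (2) of
Lemma \ref{LemDef} shows that they are not deformation equivalent, which is item (2) of
the Theorem.

For item (3), let $k$ be a subfield of $\C$. If $\sqrt{-3}\in k$, then $X$ itself is
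defined over $k$. Otherwise, there is an automorphism $\sigma$ of $\C$ over $k$, with
$\sigma(\zeta)=\zeta^2$. Suppose that a member $V$ of the family of $X$ is defined over
$k$. By item (1) of Lemma \ref{LemDef}, $V\simeq V^\sigma$ is then deformation
equivalent to $X^\sigma=\overline X$ as well. This contradicts item (2) of the Theorem,
and completes the proof. \hfill$\square$

\begin{qu}\label{QuFaithful}
Does $\Gal(\overline\Q/\Q)$ act faithfully on the set of deformation families of Fano
manifolds, of all dimensions? What is the least dimension in which it acts
non-trivially?
\end{qu}

\begin{rem}
Theorem \ref{MainTh} shows that the kernel of this action fixes $\sqrt{-3}$, and that
the least dimension is at most $11$. Our proof of Proposition \ref{PropCharts} is specific
to roots of unity of order three, and we make no claim for higher orders.
\end{rem}

\end{document}
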